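\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremz}{Theorem}
\newtheorem{corollaryz}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}

\begin{document}

\title{A linearization theorem for non-proper Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a linearization theorem for Lie groupoids in which properness is replaced by a cohomological condition on the isotropy group and its normal representation. It contains the Weinstein--Zung theorem and the smooth Reeb--Thurston theorem, and it allows non-compact isotropy and infinite holonomy. For instance, a compact leaf whose fundamental group has property (T) is stable if and only if all eigenvalues of its linear holonomy have modulus one, and the foliation is then linear around it. For isotropy groups $\Gamma\times S^1$ we show that the cohomological vanishing is necessary as well as sufficient.
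\end{abstract}

\maketitle

\section*{Introduction}

The theorem of Weinstein \cite{We} and Zung \cite{Zu}, in the general form due to Crainic and Struchiner \cite{CS}, identifies a proper Lie groupoid $\G$, near an orbit $\OO$, with its linear model $\NN_{\OO}(\G)$. Properness is restrictive in two ways. It forces the isotropy group to be compact, and it is a hypothesis on a whole neighborhood of the orbit, which is the very thing one wants to describe. Yet the heart of the proof in \cite{CS} is that a certain cocycle is a coboundary. This suggests that the real hypothesis is cohomological.

We prove a theorem of that kind. It involves only the isotropy group $G_x$ at a point $x\in\OO$, its Lie algebra $\mathfrak g_x$, and its representation on the normal space $\NN_x$. Cohomology means continuous group cohomology, with its natural topology.

\begin{theoremz}\label{main}
Let $\G$ be a Lie groupoid and $\OO$ an embedded orbit through $x$, with $\pi_0(G_x)$ finitely presented. Assume that the image of $G_x$ in $GL(\NN_x)$ has compact closure $K$, and that
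\begin{enumerate}
\item[(A)] $H^1(G_x;C^\infty(K))=0$ and $H^2(G_x;C^\infty(K))$ is Hausdorff;
\item[(B)] $H^2(G_x;C^\infty(K,\mathfrak g_x))=0$ and $H^3(G_x;C^\infty(K,\mathfrak g_x))$ is Hausdorff.
\end{enumerate}
Then there are a neighborhood $V$ of $\OO$ and a morphism $\NN_{\OO}(\G)|_V\to\G$ which is the identity over $\OO$, injective on objects, and a local diffeomorphism. If the identity component of $G_x$ is compact, it is an open embedding.
\end{theoremz}

Compact groups satisfy (A) and (B). The main new examples come from Kazhdan's property (T). The first consequence is a version of Bochner's theorem.

\begin{corollaryz}\label{cor1}
Let a discrete group with property (T) act by germs of smooth diffeomorphisms of $(\Rr^n,0)$. If all eigenvalues of all the linear parts have modulus one, then the action is smoothly linearizable.
\end{corollaryz}

The second one settles the stability question of Reeb for Kazhdan leaves. An orbit or a leaf is called stable if it has a basis of invariant neighborhoods.

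\begin{corollaryz}\label{cor2}
Let $L$ be a compact leaf of a smooth foliation, and assume that $\pi_1(L)$, or just the holonomy group of $L$, has property (T). The following are equivalent:
\begin{enumerate}
\item[(a)] $L$ is stable;
\item[(b)] all eigenvalues of the linear holonomy have modulus one;
\item[(c)] $L$ has arbitrarily small saturated neighborhoods on which the foliation is isomorphic to its linear model.
\end{enumerate}
\end{corollaryz}

For groupoids one needs property (T) in degree two as well. The resulting groups \emph{of Kazhdan type} (Definition \ref{def-Kazhdan}) include the compact Lie groups, the discrete Kazhdan groups, and the products of a compact Lie group with a lattice in $SO_0(p,q)$, $p,q\geq 3$.

\begin{corollaryz}\label{cor3}
Let $\G$ have connected $s$-fibers, let $\OO$ be compact and let $G_x$ be of Kazhdan type. The following are equivalent:
\begin{enumerate}
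\item[(a)] $\OO$ is stable;
\item[(b)] all eigenvalues of the action of $G_x$ on $\NN_x$ have modulus one;
\item[(c)] $\OO$ has arbitrarily small invariant neighborhoods $U$ with $\G|_U\cong\NN_{\OO}(\G)$.
\end{enumerate}
\end{corollaryz}

Both degrees of cohomology carry true obstructions. In the simplest situation where both occur, we obtain a complete criterion.

\begin{theoremz}\label{sharp}
Let $\Gamma$ be a finitely presented group and $\Gamma\to K$ a homomorphism with dense image in a compact Lie group. The following are equivalent:
\begin{enumerate}
\item[(1)] $H^1(\Gamma;C^\infty(K))=H^2(\Gamma;C^\infty(K))=0$;
\item[(2)] the conclusion of Theorem \ref{main} holds for every Lie groupoid and every embedded orbit such that $G_x=\Gamma\times S^1$ acts on $\NN_x$ through a representation of $K$.
\end{enumerate}
\end{theoremz}

What we do not settle is the role of the Hausdorffness assumptions in general.

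\medskip
\noindent\textbf{Problem.} \emph{Does Theorem \ref{main} remain true if one keeps only the two vanishing conditions in (A) and (B)?}

\section{The setting in more detail}

\subsection{\underline{Notations; the local model}}
We follow the notations of \cite{CS}. Manifolds are Hausdorff and second countable, and maps are $C^\infty$. The Lie groupoid $\G$ has base $M$, source $s$ and target $t$, and $\G_{\OO}$ is its restriction to the orbit $\OO$. From now on we write $H=G_x$ and $\hh=\mathfrak g_x$, and $H^0$ is the identity component of $H$.

Let $Q$ be a principal $H$-bundle with an equivariant submersion $\alpha:Q\to\NN_x$. Its gauge groupoid is
\[ \mathrm{Gauge}(Q)=(Q\times_\alpha Q)/H\rightrightarrows Q/H .\]
The fiber $P_x=s^{-1}(x)$ is a principal $H$-bundle over $\OO$. The local model $\NN_{\OO}(\G)$ is the gauge groupoid of $P_x\times\NN_x$, and its base is the normal bundle of $\OO$. When $\OO=\{x\}$ it is the action groupoid $H\ltimes \NN_x$.

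\subsection{\underline{The cohomological conditions}}
Let $E$ be a Fr\'echet space with a continuous right action of $H$. The continuous maps $H^k\to E$ form a Fr\'echet space $C^k$, and the differential is
\begin{multline*}
\delta c(h_0,\dots,h_k)=c(h_1,\dots,h_k)+\sum_{i=1}^{k}(-1)^i c(\dots,h_{i-1}h_i,\dots)\\
+(-1)^{k+1}c(h_0,\dots,h_{k-1})\cdot h_k .
\end{multline*}
Let $Z^k$ be the space of cocycles. The group $H^{k+1}(H;E)$ is Hausdorff exactly when $\delta C^k$ is closed.

Our modules consist of functions on $K$, or on a ball in $\NN_x$, with values in a finite dimensional representation $W$ of $H$. The action is always $(f\cdot h)(v)=h^{-1}f(hv)$. In low degrees,
\[ \delta\xi(h;v)=\xi(v)-h^{-1}\xi(hv),\qquad \delta u(g,h;v)=u(h;v)-u(gh;v)+h^{-1}u(g;hv).\]

\begin{definition}\label{def-acyclic}
We call $W$ \textbf{$k$-acyclic} if $H^k(H;E)=0$ and $H^{k+1}(H;E)$ is Hausdorff, either for $E=C^\infty(K,W)$ or for $E=L^2(K,W)$.
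\end{definition}

The substitution $f(\kappa)\mapsto\kappa^{-1}f(\kappa)$ turns the $\NN_x$-valued functions on $K$ into a sum of copies of the scalar ones. So (A) implies that $\NN_x$ is $1$-acyclic, and (B) that $\hh$ is $2$-acyclic.

\begin{remark}\label{rem-general}
We prove Theorem \ref{main} under these two acyclicity assumptions. For discrete $H$ we will only need finite generation. Also, $K$ may be any compact Lie group through which the isotropy representation factors.
\end{remark}

\begin{example}
If $H$ is compact, all cohomology of positive degree vanishes.

If $H$ is discrete and finitely presented and $K$ is finite, then $H^2(H;C^\infty(K))$ is finite dimensional, hence Hausdorff. By Shapiro's lemma, (A) says that the kernel of $H\to K$ has no non-zero homomorphism to $\Rr$. This is the hypothesis of Thurston's stability theorem \cite{Th}.

If $H$ is semisimple with finitely many components and $K$ is finite, (A) and (B) follow from the van Est isomorphism and the usual argument with the Casimir operator.
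\end{example}

Following Bader and Sauer \cite{BS}, a discrete group has property $[T_k]$ if its cohomology in degrees $1,\dots,k$ vanishes for all unitary coefficients. Property $[T_1]$ is property (T), and it implies finite generation \cite{BHV}.

\begin{definition}\label{def-Kazhdan}
A Lie group $H$ is \textbf{of Kazhdan type} in either of the following cases:
\begin{itemize}
\item $H$ is discrete and has property (T);
\item $H^0$ is compact, $\hh$ has an $H$-invariant inner product, and $\pi_0(H)$ is finitely presented and has property $[T_2]$.
\end{itemize}
\end{definition}

Such groups satisfy both acyclicity assumptions, for every orthogonal representation $\NN_x$ (Proposition \ref{prop-Kazhdan}).

\begin{example}
Consider the quadratic form $x_1^2+\dots+x_p^2-\sqrt2(y_1^2+\dots+y_q^2)$ with $p,q\geq3$. Its isometries with entries in $\Zz[\sqrt2]$ give a cocompact lattice $\Gamma\subset SO_0(p,q)$. Like all lattices in this group, it has property $[T_2]$. Indeed, by \cite{BS}, its unitary cohomology below the real rank comes from the invariant vectors and from the compact dual symmetric space, which has $b_1=b_2=0$.

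Galois conjugation maps $\Gamma$ onto a dense subgroup of $K=SO(p+q)$. In the corresponding linear model the orbits are dense in spheres, so it is very far from proper.
\end{example}

\subsection{\underline{Linearizability without properness}}

\begin{definition}
We call $\G$ \textbf{\'etale linearizable} at $\OO$ if there are a neighborhood $V$ of $\OO$ in its normal bundle and a morphism $\Phi:\NN_{\OO}(\G)|_V\to\G$ which is the identity on $\G_{\OO}$, injective on objects, and a local diffeomorphism.
\end{definition}

Such a $\Phi$ identifies neighborhoods of $\G_{\OO}$ in the two manifolds of arrows, and it identifies the two Lie algebroids near $\OO$. In \cite{CS} one asks for more, namely an isomorphism onto a full restriction $\G|_U$. No hypothesis on the isotropy data alone can give this. For example, take the bundle of groups over $\Rr$ whose fiber is trivial at $0$ and $\Zz/2$ elsewhere. The stronger conclusion does follow when $\G$ is proper at $x$ (Remark \ref{rem-proper}), and in the situation of Corollary \ref{cor3}.

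\subsection{\underline{Earlier work}}
The proper case is due to Weinstein \cite{We}, Zung \cite{Zu}, and Crainic and Struchiner \cite{CS}. The cohomology theory behind it was developed in \cite{CMS}. Del Hoyo and Fernandes \cite{dHF} linearize Riemannian groupoids. These need not be proper, but a compatible metric is assumed to exist around the orbit.

For germs of actions, Thurston \cite{Th} treats finite linear holonomy, already in class $C^1$. Cairns and Ghys \cite{CG} linearize \emph{analytic} actions of $SL_n(\Zz)$, $n\geq3$. They also construct a smooth action of $SL_3(\Zz)$ on $(\Rr^8,0)$ which is not linearizable. So the assumption on the eigenvalues cannot be removed from Corollary \ref{cor1}.

The closest relatives of our results concern actions on closed manifolds. After work of Zimmer and of Benveniste \cite{Be}, Fisher and Margulis \cite{FM} proved that isometric actions of Kazhdan groups are locally rigid. A cohomological criterion for local rigidity, of the same shape as (A) and based on the Nash--Moser method, was put forward by Fisher \cite{Fi}. The recent preprint \cite{TZ} produces smooth invariant metrics from measurable ones for Kazhdan groups acting on closed manifolds. Corollary \ref{cor1} is the local counterpart of these theorems. Our setting differs from theirs in two ways. A group of germs acts, a priori, on no neighborhood of the fixed point. Also, a groupoid is not given by an action: its multiplication has to be linearized too, and this is where (B) enters.

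\subsection{\underline{Plan of the paper}}
The three remaining sections contain:
\begin{itemize}
\item the fixed point case, proved by a rapidly convergent iteration in which the open mapping theorem takes the place of the Haar integral;
\item the passage to general orbits, by the gauge construction of \cite{CS};
\item the proofs of the corollaries and of Theorem \ref{sharp}.
\end{itemize}

\section{The fixed point case}

\subsection{\underline{Local groupoids}}
Let $x$ be a fixed point of $\G$. Choose coordinates $\Rr^n$ centered at $x$ in which the isotropy representation $(h,v)\mapsto hv$ is orthogonal. A tubular retraction onto $H=s^{-1}(x)$, together with $s$, identifies a neighborhood of $H$ in $\G$ with a neighborhood of $H\times\{0\}$ in $H\times\Rr^n$. The arrow $(h,v)$ has source $v$ and target $t(h,v)$, and the product has the form
\[ (g,t(h,v))\,(h,v)=(m(g,h,v),v).\]
The maps $t$ and $m$ are defined near $v=0$. There they satisfy $t(h,v)=hv+O(|v|^2)$, $m(g,h,0)=gh$, and
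\begin{align}
t(m(g,h,v),v)&=t(g,t(h,v)),\label{G1}\\
m(m(f,g,t(h,v)),h,v)&=m(f,m(g,h,v),v).\label{G2}
\end{align}
We call any pair $(t,m)$ with these properties a \textbf{local groupoid}. We call it a \textbf{local action} if $m(g,h,v)=gh$; for discrete $H$ this is automatic.

A map $\Phi(h,v)=(\psi(h,v),\phi(v))$ is a morphism from the linear model when
\begin{align}
t(\psi(h,v),\phi(v))&=\phi(hv),\label{E1}\\
m(\psi(g,hv),\psi(h,v),\phi(v))&=\psi(gh,v).\label{E2}
\end{align}
We will solve these equations for $g,h,gh$ in a suitable compact set $\Omega\subset H$.

By a \emph{domain} in $H$ we mean a compact submanifold with boundary, of codimension zero. A \emph{word} is a non-empty finite sequence $w$ of elements of $\Omega$, and $\bar w\in H$ is its product. A \emph{move} replaces two adjacent letters $g,h$ with $gh\in\Omega$ by the single letter $gh$, or does the opposite.

\begin{lemma}\label{lem-words}
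If $\pi_0(H)$ is finitely presented, there is a domain $\Omega$, with $1$ in its interior, such that:
\begin{enumerate}
\item[(i)] every element of $H$ is a product of interior points of $\Omega$;
\item[(ii)] for every $L$ there is $L'$ such that any two words of length at most $L$ with the same product are joined by at most $L'$ moves.
\end{enumerate}
\end{lemma}

\begin{proof}
An extension of a finitely presented group by a connected Lie group is compactly presented \cite[Ch.~8]{CH}. So there are a compact symmetric neighborhood $S$ of $1$ and $p\geq2$ such that $H$ has the generating set $S^p$, with defining relations those of the form $gh=k$. Choose a domain $\Omega\subset S^{p+1}$ with $S^p$ in its interior. Then (i) holds. The words in $S^p$ modulo moves form a group, which is therefore $H$.

A letter of $\Omega$ splits into letters of $S$ in at most $p$ moves. So for (ii) it suffices to bound the number of moves which reduce a word in $S$, of length $L$ and product $1$, to the word $(1)$. These words form a compact set, and each of them can be reduced. If $(h_i)$ and $(h_i')$ are two nearby ones, then $a_i=(h_1\cdots h_i)^{-1}h_1'\cdots h_i'$ lies in $S$. We have $a_0=a_L=1$ and $h_ia_i=a_{i-1}h_i'$, so the two words are joined by $2L+2$ moves. Compactness gives the bound.
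\end{proof}

\begin{theorem}\label{th-local}
Let $(t,m)$ be a local groupoid and let $\Omega$ be as in Lemma \ref{lem-words}. Assume that $\Rr^n$ is $1$-acyclic and that $\hh$ is $2$-acyclic. Then there are a closed ball $B$ around $0$ and maps $\phi:B\to\Rr^n$, $\psi:\Omega\times B\to H$ which satisfy \eqref{E1} and \eqref{E2} for $g,h,gh\in\Omega$. Moreover, $\phi$ and all $\psi(\cdot,v)$ are embeddings, and
\begin{equation}\label{normal}
\phi(0)=0,\qquad \psi(h,0)=h.
\end{equation}
For a local action one can take $\psi(h,v)=h$, and neither the condition on $\hh$ nor property (ii) of $\Omega$ is needed.
\end{theorem}

\subsection{\underline{Rescaling; norms}}
As in \cite{CS}, replace $(t,m)$ by
\[ t_\lambda(h,v)=\lambda^{-1}t(h,\lambda v),\qquad m_\lambda(g,h,v)=m(g,h,\lambda v).\]
As $\lambda\to0$ these maps converge to $hv$ and $gh$, with all derivatives, on compact sets. It suffices to prove the theorem for one small $\lambda$, with $B$ the closed unit ball. We drop $\lambda$ from the notation. The constants in $\lesssim$ and $O(\cdot)$ may depend on the order of the norms and on the compact sets involved, but they are uniform for small $\lambda$.

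We write $\|\cdot\|_l$ for $C^l$-norms. For a map on $H^k\times B$ and a domain $D$, the norm $\|\cdot\|_{l,D}$ is taken with all the group variables in $D$. The following facts are standard on compact manifolds with corners (see \cite{Ha}, and \cite{Se} for the extension).
\begin{itemize}
\item Interpolation: $\|f\|_j\lesssim\|f\|_0^{1-j/l}\|f\|_l^{j/l}$ for $j\leq l$.
\item Composition: $\|f\circ g\|_l\lesssim 1+\|f\|_l+\|g\|_l$ for maps bounded in $C^1$. A similar bound holds for the inverse of a map which is $C^1$-close to the identity.
\item There are linear extension operators, bounded in every $C^l$-norm.
\item There are linear smoothing operators $S_\tau$, $\tau\geq1$, with $\|S_\tau f\|_{l+j}\lesssim\tau^j\|f\|_l$ and $\|f-S_\tau f\|_0\lesssim\tau^{-l}\|f\|_l$.
\end{itemize}

We consider maps $\Phi=(\psi,\phi)$ on $\Omega\times B$ which are close to the identity and satisfy \eqref{normal}. Write $\psi(h,v)=h\exp a(h,v)$. Norms, differences and smoothings of such maps always refer to the vector valued pair $(a,\phi-\mathrm{id})$. Thus the identity has norm $0$.

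The \textbf{error} $e(\Phi)$ is the largest distance between the two sides of \eqref{E1} or \eqref{E2}, for $v\in B$ and $g,h,gh\in\Omega$. In these equations the unknowns are evaluated only at points which do not depend on them. Therefore
\begin{equation}\label{lip}
|e(\Phi)-e(\Phi')|\lesssim\|\Phi-\Phi'\|_0 .
\end{equation}

\subsection{\underline{A substitute for averaging}}
The next result is the only place where acyclicity is used. It says that an approximate cocycle is close to a coboundary, with a fixed loss of derivatives.

\begin{proposition}\label{prop-linear}
Let $k\in\{1,2\}$, let $W$ be $k$-acyclic and let $D$ be a domain. There are a domain $D'$ and an integer $d\geq1$ with the following property. For every smooth $c:H^k\times B\to W$ and every $\theta>0$ there is a smooth $u:H^{k-1}\times B\to W$ such that
\[ \|c-\delta u\|_{0,D}\lesssim\|\delta c\|_{d,D'}+\theta,\qquad \|u\|_{l,D}\lesssim\|c\|_{l+d,D'}+\theta\quad\text{for all } l .\]
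If $c$ vanishes at $v=0$, so does $u$.
\end{proposition}

\begin{proof}
Fix a domain $D_1$ which is large compared with $D$.

\emph{Step 1: cochains on $K$.} Let $E$ be as in Definition \ref{def-acyclic}. For an $E$-valued cochain $b$, let $|b|$ be the supremum of the $L^1(K)$-norms of its values, with all variables in $D_1$. This is a continuous seminorm.

The map $\delta:C^{k-1}\to Z^k$ is onto, hence open. So there is a continuous seminorm $p\geq|\cdot|$ on $C^k$ with $\inf\{|w|:\delta w=z\}\leq p(z)$ for all $z\in Z^k$. The map $\delta:C^k\to C^{k+1}$ has closed image, hence is open onto it. So there is a continuous seminorm $q$ with $\inf_{z\in Z^k}p(b-z)\leq q(\delta b)$ for all $b$. Combining the two, for every $b\in C^k$ and $\theta>0$ there is $w\in C^{k-1}$ with
\begin{equation}\label{open}
|b-\delta w|\leq q(\delta b)+\theta,\qquad |w|\leq p(b)+q(\delta b)+\theta .
\end{equation}
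On $C^\infty(K,W)$-valued cochains, each of the seminorms $p$, $q$ and $q\circ\delta$ is bounded by a multiple of the supremum of the $C^{d_0}(K)$-norms over a domain $D'$, for suitable $d_0$ and $D'$.

\emph{Step 2: from $K$ to the ball.} Extend functions on $B$ to periodic ones and expand them in real Fourier series. This gives $f=\sum_{j\in\Zz^n}\ell_j(f)\chi_j$ on $B$, where the $\ell_j$ are linear and
\[ |\ell_j(f)|\lesssim(1+|j|)^{-l}\|f\|_l,\qquad \|\chi_j\|_l\lesssim(1+|j|)^l .\]
Define $A_j:C^\infty(B,W)\to C^\infty(K,W)$ and $R_j:L^1(K,W)\to C^\infty(B,W)$ by
\[ A_jf(\kappa)=\ell_j\big(v\mapsto f(\kappa v)\big),\qquad R_jf(v)=\int_Kf(\kappa)\,\chi_j(\kappa^{-1}v)\,d\kappa .\]
Both maps are $H$-equivariant, so they commute with $\delta$. We have $\sum_jR_jA_j=\mathrm{id}$, because $\sum_jA_jf(\kappa)\chi_j(\kappa^{-1}v)=f(v)$ for every $\kappa$. Also,
\[ \|A_jf\|_{d_0}\lesssim(1+|j|)^{-l}\|f\|_{l+d_0},\qquad \|R_jf\|_l\lesssim(1+|j|)^l\|f\|_{L^1}.\]
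Apply \eqref{open} to $b=A_jc$, with $\theta e^{-|j|}$ in place of $\theta$, to get $w_j$. Put $u_0=\sum_jR_jw_j$ and $d=d_0+n+1$. On $D_1$ the cochain $u_0$ is continuous with values in $C^\infty(B,W)$. Its $C^l(B)$-norms are $\lesssim\|c\|_{l+d,D'}+\theta$. Moreover
\[ c-\delta u_0=\sum_jR_j(A_jc-\delta w_j)=O(\|\delta c\|_{d,D'}+\theta)\]
wherever the group variables and their product lie in $D_1$. For $k=1$ take $u=u_0$.

\emph{Step 3: smoothness along $H$.} Let $k=2$. Choose a compactly supported smooth $\beta$ on $H$ with integral one for a right Haar measure, and put
\[ u(h;v)=\int_H\beta(g)\big(c(g,h;v)+u_0(gh;v)-h^{-1}u_0(g;hv)\big)\,dg \]
for $h$ near $D\cup D\cdot D$; cut it off further out. Then $u-u_0=\int\beta(g)(c-\delta u_0)(g,\cdot)\,dg$, so the first estimate persists. In the middle term, substitute $g\mapsto gh^{-1}$, so that derivatives in $h$ fall on $\beta$. In the last term they become derivatives in $v$. So $u$ is smooth and satisfies the second estimate.

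Finally, $\delta$ commutes with replacing a function on $B$ by its value at $0$. So if $c$ vanishes at $v=0$, we may subtract $u(\,\cdot\,;0)$ from $u$.
\end{proof}

\begin{remark}\label{rem-exact}
Suppose that $H$ is discrete and finitely generated and that $H^2(H;C^\infty(K))=0$. Then $H^2(H;C^\infty(B))=0$, with no assumption on $H^3$. Indeed, if $c$ is a cocycle, we can solve $\delta w_j=A_jc$ exactly, with $w_j$ rapidly decreasing in $j$ on a finite symmetric generating set. By the equation itself, $w_j(h)$ is then rapidly decreasing for every $h$. So $\sum R_jw_j$ is a primitive of $c$.
\end{remark}

\subsection{\underline{Extending approximate morphisms}}
Proposition \ref{prop-linear} needs its input on a larger set than the one on which it gives an output. The finite presentation makes up for this.

\begin{lemma}\label{lem-extend}
Let $D\supset\Omega$ be a domain. If $\lambda$ and $\|\Phi\|_2$ are small, there is $\hat\Phi=(\hat\psi,\phi)$ on $D\times B$, satisfying \eqref{normal}, such that:
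\begin{enumerate}
\item[(a)] $\hat\Phi$ satisfies \eqref{E1} and \eqref{E2} up to $O(e(\Phi))$ for $g,h,gh\in D$;
\item[(b)] $\hat\Phi=\Phi+O(e(\Phi))$ on $\Omega\times B$;
\item[(c)] $\|\hat\Phi\|_l\lesssim1+\|\Phi\|_l$ for all $l$, and $\|\hat\Phi\|_2\to0$ as $\lambda$ and $\|\Phi\|_2$ tend to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\psi$ to words by the rule
\[ \psi(hw,v)=m\big(\psi(h,\bar wv),\psi(w,v),\phi(v)\big),\]
where $hw$ is the word $w$ preceded by the letter $h$. We only use words of bounded length, and we write $\approx$ for equality up to $O(e(\Phi))$. Induction on the length of $w$ gives, using first \eqref{G1} and then \eqref{G2},
\begin{align*}
t(\psi(w,v),\phi(v))&\approx\phi(\bar wv),\\
\psi(ww',v)&\approx m\big(\psi(w,\bar w'v),\psi(w',v),\phi(v)\big).
\end{align*}
By the second formula and the definition of $e(\Phi)$, one move changes $\psi(w,v)$ by $O(e(\Phi))$. By Lemma \ref{lem-words}(ii), $\psi(w,v)\approx\psi(w',v)$ whenever $\bar w=\bar w'$.

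By Lemma \ref{lem-words}(i), $D$ is covered by finitely many open sets on each of which $h$ is the product of a word $w_i(h)$ depending smoothly on $h$. With a subordinate partition of unity $\beta_i$, put
\[ \hat\psi(h,v)=h\exp\sum_i\beta_i(h)\log\big(h^{-1}\psi(w_i(h),v)\big).\]
Then $\hat\psi(\bar w,v)\approx\psi(w,v)$, and (a) and (b) follow. The map $\hat\psi$ is built from $\Phi$ and $m$ by a bounded number of compositions. It equals $h$ when $\Phi$ is the identity and $m=gh$. This gives (c).
\end{proof}

For a local action and $\psi(h,v)=h$, the construction gives $\hat\psi(h,v)=h$, and property (ii) is not used.

\subsection{\underline{The deformation cocycle and the Newton step}}
We will apply Proposition \ref{prop-linear} twice: to $W=\hh$ with $k=2$, and then to $W=\Rr^n$ with $k=1$. The domains are fixed once and for all, in the reverse order. The output of the second application must cover $\Omega$. The output of the first must cover the input of the second. The domain in Lemma \ref{lem-extend} must cover the input of the first. Each time we leave room for products and for cutting off. We omit these domains from the notation. Let $d$ be the larger of the two losses, and put $r=102d$.

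\begin{proposition}\label{prop-step}
There are $\gamma>0$ and constants $C_l$ such that the following holds for all small $\lambda$ and $\eps$. If
\[ \|\Phi\|_2\leq\gamma,\qquad e(\Phi)\leq\eps,\qquad 1+\|\Phi\|_r\leq\eps^{-1},\]
then there is $\Phi_+$, satisfying \eqref{normal}, with
\[ e(\Phi_+)\leq\eps^{3/2},\qquad\|\Phi_+-\Phi\|_0\leq\eps^{0.9},\qquad 1+\|\Phi_+\|_l\leq C_l\,\eps^{-1/4}(1+\|\Phi\|_l)\]
for all $l\geq r$.
\end{proposition}

\begin{proof}
Put $M_l=1+\|\Phi\|_l$. We will repeatedly use the following case of interpolation:
\begin{equation}\label{interp}
\text{if }\ \|f\|_0\lesssim\eps^{a},\ a\leq2,\ \text{ and }\ \|f\|_{100d}\lesssim\eps^{-1},\ \text{ then }\ \|f\|_d\lesssim\eps^{a-0.03}.
\end{equation}

\emph{The cocycle.} Take $\hat\Phi$ from Lemma \ref{lem-extend} and extend it to the ball $2B$ by an extension operator. For small $\gamma$ and $\lambda$ it is an embedding, $C^2$-close to the identity. Pull back $(t,m)$ by $\hat\Phi$. That is, define $(t',m')$, for $v\in\frac32B$, by
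\begin{align*}
\phi(t'(h,v))&=t(\hat\psi(h,v),\phi(v)),\\
\hat\psi(m'(g,h,v),v)&=m\big(\hat\psi(g,t'(h,v)),\hat\psi(h,v),\phi(v)\big).
\end{align*}
The pair $(t',m')$ again satisfies \eqref{G1} and \eqref{G2}. Write
\[ t'(h,v)=h\,(v+\eta(h;v)),\qquad m'(g,h,v)=gh\exp c(g,h;v).\]
The cochains $\eta$ and $c$ vanish at $v=0$ and are bounded in $C^2$ over $\frac32B$. Over $B$, where all norms are taken from now on, Lemma \ref{lem-extend} and \eqref{interp} give
\[ \|(\eta,c)\|_0\lesssim\eps,\qquad\|(\eta,c)\|_l\lesssim M_l,\qquad\|(\eta,c)\|_d\lesssim\eps^{0.97}.\]
By Taylor's formula, moving the arguments of $\eta$ or $c$ a distance $\rho$ from a point with $v\in B$ changes their values by $O(\eps^{0.97}\rho+\rho^2)$. So, up to $O(\eps^{1.97})$, the identities \eqref{G1} and \eqref{G2} read
\begin{align*}
c(g,h;v)\,v+\eta(gh;v)&=\eta(h;v)+h^{-1}\eta(g;hv),\\
h^{-1}c(f,g;hv)+c(fg,h;v)&=c(g,h;v)+c(f,gh;v).
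\end{align*}
Here $H$ acts on $\hh$ by the adjoint action, and $c\,v$ denotes the action of $\hh$ on $\Rr^n$. In other words,
\begin{equation}\label{cocycle}
\|\delta\eta-c\,v\|_0\lesssim\eps^{1.97},\qquad\|\delta c\|_0\lesssim\eps^{1.97}.
\end{equation}

\emph{Correcting the multiplication.} By \eqref{interp}, $\|\delta c\|_d\lesssim\eps^{1.94}$. Proposition \ref{prop-linear}, with $\theta=\eps^2$, gives an $\hh$-valued $1$-cochain $u$ with
\[ \|c+\delta u\|_0\lesssim\eps^{1.94},\qquad\|u\|_0\lesssim\eps^{0.97},\qquad\|u\|_{l-d}\lesssim M_l .\]

\emph{Correcting the target.} Put $\zeta=\eta+u\,v$. Since $\delta(u\,v)=(\delta u)\,v$, we have
\[ \delta\zeta=(\delta\eta-c\,v)+(c+\delta u)\,v=O(\eps^{1.94}).\]
By \eqref{interp}, $\|\zeta\|_d\lesssim\eps^{0.94}$ and $\|\delta\zeta\|_d\lesssim\eps^{1.91}$. Proposition \ref{prop-linear} now gives $\xi:B\to\Rr^n$ with
\[ \|\zeta+\delta\xi\|_0\lesssim\eps^{1.91},\qquad\|\xi\|_0\lesssim\eps^{0.94},\qquad\|\xi\|_{l-2d}\lesssim M_l .\]
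Both $u$ and $\xi$ vanish at $v=0$, and both are small in $C^1$ by \eqref{interp}.

\emph{The new map.} Let $\Psi(h,v)=(h\exp u(h;v),\,v+\xi(v))$ on $\Omega\times B$. Insert it into \eqref{E1} and \eqref{E2} for the pair $(t',m')$. By Taylor's formula again, the two defects are
\[ h\,(\eta+u\,v+\delta\xi)+O(\eps^{1.88})\qquad\text{and}\qquad c+\delta u+O(\eps^{1.88}).\]
Both are $O(\eps^{1.88})$. The map $\hat\Phi$ carries $(t',m')$ to $(t,m)$ and is bounded in $C^1$. Hence $\Phi'=\hat\Phi\circ\Psi$ satisfies \eqref{normal} and
\[ e(\Phi')\lesssim\eps^{1.88},\qquad\|\Phi'-\Phi\|_0\lesssim\eps^{0.94},\qquad\|\Phi'\|_{l-2d}\lesssim M_l .\]

\emph{Smoothing.} Let $\tau=\eps^{-1/(8d)}$, and let $\Phi_+$ be $S_\tau\Phi'$ minus its value at $v=0$. Then
\[ \|\Phi_+\|_l\lesssim\tau^{2d}M_l=\eps^{-1/4}M_l,\qquad\|\Phi_+-\Phi'\|_0\lesssim\tau^{-100d}\eps^{-1}\leq\eps^{11}.\]
With \eqref{lip}, this gives the three estimates for small $\eps$.
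\end{proof}

For a local action and $\psi(h,v)=h$ we have $c=0$ and we take $u=0$. The condition on $\hh$ is then not used, and $\Phi_+$ again has $\psi(h,v)=h$.

\subsection{\underline{End of the proof of Theorem \ref{th-local}}}
Fix a small $\eps_0$ and put $\eps_{i+1}=\eps_i^{3/2}$. Let $\Phi_0$ be the identity, and choose $\lambda$ so small that $e(\Phi_0)\leq\eps_0$. Define $\Phi_{i+1}=(\Phi_i)_+$, using $\eps=\eps_i$.

The hypotheses of Proposition \ref{prop-step} persist. The bound on the error is part of its conclusion. If $C_r\eps_0^{1/4}\leq1$, then $1+\|\Phi_{i+1}\|_r\leq\eps_{i+1}^{-1}$. Interpolation between $C^0$ and $C^r$ then gives $\|\Phi_{i+1}-\Phi_i\|_2\leq\eps_i^{1/2}$, and $\sum\eps_i^{1/2}\leq\gamma$ for small $\eps_0$.

Now fix $l\geq r$. Since $\eps_0\cdots\eps_i\geq\eps_i^3$, we have $\|\Phi_{i+1}-\Phi_i\|_{2l}\lesssim C_{2l}^{\,i}\,\eps_i^{-3/4}$. By interpolation,
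\[ \|\Phi_{i+1}-\Phi_i\|_l\lesssim C_{2l}^{\,i/2}\,\eps_i^{(0.9-0.75)/2},\]
which is summable. So the $\Phi_i$ converge in $C^\infty$. The limit has error zero and satisfies \eqref{normal}. Its $C^2$-norm is at most $\gamma$, so $\phi$ and the $\psi(\cdot,v)$ are embeddings. \qed

\subsection{\underline{Comments on the proof}}
The rescaling comes from \cite{CS}. The relations \eqref{cocycle} say that $(c,\eta)$ is an approximate deformation cocycle of the linear model, in the sense of \cite{CMS}. The Moser argument of \cite{CS} would require a vanishing theorem for each of the non-linear groupoids $(t_\lambda,m_\lambda)$, and without properness none is available. Newton's method needs one only for the linear model.

An iteration on approximate morphisms was already Zung's method \cite{Zu}. Keeping the structure fixed and improving a map into it is the usual device of KAM theory \cite{Ze}. Here it has the advantage that the ball $B$ never shrinks. In this way the invariant neighborhood $\phi(B)$ is produced together with the linearization.

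\section{General orbits; the proof of Theorem \ref{main}}

\subsection{\underline{From the local solution to a morphism}}
Since $\OO$ is embedded, there is a slice at $x$. This is a small submanifold $\Sigma$, of dimension complementary to $\OO$ and transverse to the orbits, with $\Sigma\cap\OO=\{x\}$. By \cite[\S3.2]{CS}, $\G|_\Sigma$ is a Lie groupoid with fixed point $x$, and $t:s^{-1}(\Sigma)\to M$ is a submersion. The isotropy group and the isotropy representation of $\G|_\Sigma$ at $x$ are those of $\G$.

\begin{lemma}\label{lem-slice}
Under the hypotheses of Theorem \ref{main}, or of Remark \ref{rem-general}, $\G|_\Sigma$ is \'etale linearizable at $x$.
\end{lemma}

\begin{proof}
Theorem \ref{th-local} gives arrows $\Phi(h,v)$ from $\phi(v)$ to $\phi(hv)$, for $h\in\Omega$, such that $\Phi(g,hv)\Phi(h,v)=\Phi(gh,v)$ when $g,h,gh\in\Omega$. Define $\Phi(h,v)$ for every $h\in H$ by multiplying such arrows along a word with product $h$. Moves do not change the result, so it does not depend on the word.

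If $H$ is discrete and only finitely generated, we argue differently. Then $\G|_\Sigma$ is \'etale. Two words with the same product give two sections of $s$ over $\phi(B)$ which agree at $x$. The set where they agree is open and closed, so they coincide.

We obtain a morphism $\Phi:H\ltimes B^\circ\to\G|_\Sigma$, where $B^\circ$ is the open ball. It is smooth, because the word can locally be chosen smoothly in $h$. It is a local diffeomorphism near the units. Translation by the bisections $\Phi(g,\cdot)$ shows that it is one everywhere.
\end{proof}

\subsection{\underline{From the slice to the orbit}}
The following is the Morita invariance argument of \cite{CS}, adapted to \'etale morphisms. Together with Lemma \ref{lem-slice}, it proves Theorem \ref{main}.

\begin{proposition}\label{prop-orbit}
If $\G|_\Sigma$ is \'etale linearizable at $x$ and the isotropy representation is orthogonal, then $\G$ is \'etale linearizable at $\OO$. If $H^0$ is compact, the linearization can be chosen to be an open embedding.
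\end{proposition}

\begin{proof}
Let $\Phi:H\ltimes B^\circ\to\G|_\Sigma$ be the given morphism, with base map $\phi$, and put $P=s^{-1}(\Sigma)$. Cover $\OO$ by open sets $U_i\subset M$ carrying sections $\sigma_i:U_i\to P$ of $t$. Along $\OO$ the maps $\sigma_i^{-1}\sigma_j$ take values in $H$. So, near $\OO$, they lift uniquely through $\Phi$, by lifts which extend these values:
\[ \sigma_i^{-1}\sigma_j=\Phi(h_{ij},\alpha_j),\qquad \alpha_j=\phi^{-1}\circ s\circ\sigma_j,\qquad \alpha_i=h_{ij}\alpha_j .\]
By uniqueness, $h_{ij}h_{jk}=h_{ik}$ near $\OO$. After passing to a locally finite cover and shrinking it, these identities hold on all the overlaps.

Let $Q$ be the principal $H$-bundle over $U=\bigcup U_i$ with local sections $q_i$ related by $q_j=q_ih_{ij}$. Define $\alpha:Q\to\NN_x$ and $J:Q\to P$ by
\[ \alpha(q_ih)=h^{-1}\alpha_i,\qquad J(q_ih)=\sigma_i\,\Phi(h,h^{-1}\alpha_i).\]
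The map $J$ covers the identity of $U$ and is a local diffeomorphism on each fiber, so it is a local diffeomorphism. Since $s\circ J=\phi\circ\alpha$, the equivariant map $\alpha$ is a submersion. Also, $J$ identifies $\alpha^{-1}(0)$ with $P_x$. Therefore
\begin{equation}\label{gauge}
\mathrm{Gauge}(Q)\to\G,\qquad [q,q']\mapsto J(q)J(q')^{-1}
\end{equation}
is a morphism and a local diffeomorphism, and it is the identity on $U$ and on $\G_{\OO}$.

It remains to recall from \cite[\S3.1]{CS} that $\mathrm{Gauge}(Q)$ is isomorphic to $\NN_{\OO}(\G)$ near $\OO$. An equivariant tubular retraction of $Q$ onto $P_x$, together with $\alpha$, embeds an invariant neighborhood of $P_x$ as an open subset of $P_x\times\NN_x$. This uses only that $H$ acts freely and properly on $Q$.

Now let $H^0$ be compact. The preimage $N$ of the units under $\Phi$ is a closed submanifold of $H\times B^\circ$, and $N\to B^\circ$ is a local diffeomorphism. The part of $N$ lying in one component of $H\times B^\circ$ is proper over $B^\circ$, so it is a covering or is empty. The fiber of $N$ over $0$ is $\{1\}$. Hence $N$ consists of the units, and $\Phi$ is injective. Then $J$ and \eqref{gauge} are injective as well.
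\end{proof}

\begin{remark}\label{rem-proper}
If $\G$ is proper at $x$, any neighborhood of $H$ in $\G|_\Sigma$ contains the full restriction to a small ball. After shrinking, $\Phi$ is then an isomorphism onto $\G|_\Sigma$, and \eqref{gauge} is an isomorphism onto $\G|_U$. So Theorem \ref{main} contains the main theorem of \cite{CS}.
\end{remark}

\section{On the hypothesis; the proofs of the corollaries and of Theorem \ref{sharp}}

\subsection{\underline{Groups of Kazhdan type}}
The ultrapower argument below is well known in this context; compare \cite{FM,BS}. We include it because we assume less finiteness than is customary.

\begin{proposition}\label{prop-Kazhdan}
If $H$ is of Kazhdan type and $\NN_x$ is an orthogonal representation, then $\NN_x$ is $1$-acyclic and $\hh$ is $2$-acyclic.
\end{proposition}

\begin{proof}
We use the orthogonal representations $E=L^2(K,\NN_x)$ and $E=L^2(K,\hh)$. The second one is zero if $H$ is discrete. Let $\Gamma=\pi_0(H)$. Since $H^0$ is compact, the inflation $H^*(\Gamma;E^{H^0})\to H^*(H;E)$ is bijective (see \cite[\S3.1]{BS}). By the open mapping theorem it is a homeomorphism. So it suffices to prove the following claim.

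\emph{Let $\Gamma$ be finitely generated and $k=1$, or finitely presented and $k=2$. If $H^k(\Gamma;E)=0$ for all orthogonal representations $E$, then $H^{k+1}(\Gamma;E)$ is Hausdorff for all of them.}

We show that $\delta:C^k/Z^k\to C^{k+1}$ is a topological embedding; its image is then closed. If it is not, there are a finite set $\Omega$ and cochains $c_i$ such that $\delta c_i\to0$ pointwise, while the distance from $c_i$ to $Z^k$, in the supremum over $\Omega$, stays away from $0$. We may take $\Omega$ to be a large ball of $\Gamma$, which satisfies Lemma \ref{lem-words} if $k=2$. After subtracting cocycles and rescaling, this distance is $1$ and $c_i$ is bounded by $2$ on $\Omega$.

If $k=1$, then $c_i(h)$ is bounded for each $h$, because $\Omega$ generates.

If $k=2$, consider the product $(g,a)(h,b)=(gh,\,a\cdot h+b+c_i(g,h))$ on $\Gamma\times E$. It is associative up to $\delta c_i$. For a word $w$, let $(\bar w,c_i(w))$ be the product of the elements $(h,0)$, where $h$ runs through the letters of $w$, in some fixed bracketing. For fixed words,
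\[ c_i(ww')=c_i(w)\cdot\bar w'+c_i(w')+c_i(\bar w,\bar w')+o(1),\]
and a move changes $c_i(w)$ by a bounded amount. Choose a word $w_h$ for each $h$ and put $b_i(h)=c_i(w_h)$. Comparing $w_gw_h$ with $w_{gh}$ shows that $c_i+\delta b_i$ is pointwise bounded. Replace $c_i$ by this cochain; its distance to $Z^2$ is unchanged.

In both cases the $c_i$ define a cocycle with values in an ultrapower of $E$. By assumption it is a coboundary. So there are $u_i$ with $c_i-\delta u_i\to0$ on $\Omega$ along the ultrafilter. This contradicts the normalization of the distance.
\end{proof}

\begin{lemma}\label{lem-bounded}
Let $H$ be of Kazhdan type. A finite dimensional real representation of $H$ in which all eigenvalues have modulus one is orthogonal.
\end{lemma}

\begin{proof}
Suppose first that the representation is irreducible. Its image spans a simple algebra, on which the trace form is non-degenerate. The traces $\mathrm{tr}(hh')$ are bounded for $h,h'\in H$. So the image is bounded, and it preserves an inner product.

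Otherwise, by induction on the dimension, the representation is an extension of two orthogonal ones. It splits, because $H^1$ vanishes for orthogonal coefficients.
\end{proof}

\subsection{\underline{The corollaries}}

\begin{proof}[Proof of Corollary \ref{cor1}]
Representatives of the germs define a local action. By Lemma \ref{lem-bounded} its linear part is orthogonal, and by Proposition \ref{prop-Kazhdan} it is $1$-acyclic. Apply Theorem \ref{th-local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Clearly (c) implies (a).

Suppose that (b) fails. Then some $h\in H$ has an eigenvalue of modulus greater than one. A local bisection of $\G|_\Sigma$ through $h$ induces a local diffeomorphism $f$ of $\Sigma$ with linear part $h$. By the unstable manifold theorem there is $y\in\Sigma\setminus\{x\}$ with $f^{-i}(y)\to x$. Every invariant neighborhood of $\OO$ then contains the point $y\notin\OO$. So (a) fails.

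Assume (b). By Lemma \ref{lem-bounded}, Proposition \ref{prop-Kazhdan} and Theorem \ref{main} (with Remark \ref{rem-general}), there is an open embedding $\Phi:\NN_{\OO}(\G)|_V\to\G$. Since $\OO$ is compact, we may take for $V$ an arbitrarily small open disc bundle of the invariant metric. Then $V$ is invariant, and a radial diffeomorphism gives $\NN_{\OO}(\G)|_V\cong\NN_{\OO}(\G)$. Let $U\subset M$ be the image of $V$.

The image of an $s$-fiber under $\Phi$ is open in the corresponding $s$-fiber of $\G$. We claim that it is also closed. Let $\Phi(a_i)\to g$, with all $a_i$ in one $s$-fiber. The targets of the $a_i$ lie in a compact sphere bundle, so $t(g)\in U$. The arrows $g\Phi(a_i)^{-1}$ converge to the unit at $t(g)$, so they eventually lie in the image of $\Phi$. Hence so does $g$.

Since the $s$-fibers of $\G$ are connected, $\Phi$ maps onto $s^{-1}(U)$. So $U$ is invariant, and (c) holds.
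\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Property (T) passes to quotients, so in both cases the holonomy group has it. The implications (c)$\Rightarrow$(a)$\Rightarrow$(b) are proved as above.

Assume (b). By Corollary \ref{cor1} and Lemma \ref{lem-bounded}, the holonomy is conjugate to the linear holonomy, which is orthogonal. The germ of a foliation along a compact leaf is determined by the conjugacy class of its holonomy homomorphism \cite[\S2.3]{CC}. So the foliation agrees with its linear model on small disc bundles. Each leaf of the model stays in a compact sphere bundle, so these disc bundles are saturated. A radial diffeomorphism identifies each of them with the whole model.
\end{proof}

\subsection{\underline{Necessity; the proof of Theorem \ref{sharp}}}

\begin{proof}[Proof that (2) implies (1)]
Choose an orthogonal representation $\Rr^n$ of $K$ with a vector $v_0\neq0$ whose stabilizer is trivial. Given $f\in C^\infty(K)$, view it as a function on the orbit $Kv_0$. Extend it to a function $f_0$ supported in a thin tube, using an equivariant retraction and an invariant cut-off. Put
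\[ \tilde f(v)=\sum_{j\geq0}e^{-j^2}f_0(2^jv).\]
This function is smooth and flat at $0$. The map $f\mapsto\tilde f$ is linear and equivariant, and $\tilde f$ restricts to $e^{-j^2}f$ on the orbit of $2^{-j}v_0$. So a $C^\infty(K)$-valued cocycle $c$ is a coboundary as soon as $\tilde c$ is one on some ball around $0$.

Let $c$ be a $1$-cocycle. Let $\Gamma$ act on $\Rr^n\times\Rr$ by
\[ h(v,y)=(hv,\,y+\tilde c(h;v)),\]
and let $S^1$ act trivially. A linearization of the action groupoid, defined over a ball, preserves the $\Gamma$-components of the arrows. So its base map $\phi$ conjugates the linear action of $\Gamma$ to this one. After composing with $(d\phi_0)^{-1}$ we may assume that $d\phi_0=\mathrm{id}$. Then $\phi$ maps a small ball of $\Rr^n\times\{0\}$ onto an invariant graph $y=f(v)$. Its invariance says that $\tilde c=-\delta f$.

Let $c$ be a normalized $2$-cocycle. Consider the groupoid $\Gamma\times S^1\times\Rr^n$ over $\Rr^n$ with product
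\[ (g,z,hv)(h,z',v)=\big(gh,\,zz'e^{i\tilde c(g,h;v)},\,v\big).\]
A linearization over a ball sends $(h,1,v)$ to $(h,e^{iu(h;v)},\phi(v))$, where $\phi$ is equivariant and $u(h;0)=0$. Multiplicativity says that $\tilde c(g,h;\phi(v))+\delta u(g,h;v)$ lies in $2\pi\Zz$. This function vanishes at $v=0$, hence everywhere. So $\tilde c$ is a coboundary near $0$.
\end{proof}

\begin{proof}[Proof that (1) implies (2)]
By Proposition \ref{prop-orbit} we may assume that $x$ is a fixed point. Apply Theorem \ref{th-local} to the local groupoid along the open compact subgroup $S^1$. Since $S^1$ acts trivially on $\NN_x$, the arrows near $S^1$ form a trivial bundle of circle groups. Conjugation by a local bisection through a point of $\Gamma\times S^1$ preserves this trivialization near $x$, because it does so at $x$ and $\mathrm{Aut}(S^1)$ is discrete.

In particular, bisections through points of $S^1$ act trivially on the base. So the local bisections induce an action of $\Gamma$ by germs. Condition (A) holds for $\Gamma$, since a vanishing $H^2$ is Hausdorff. By Theorem \ref{th-local} we may assume that this action is linear.

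Choose bisections through a finite set of generators of $\Gamma$, over a closed ball $B$. Take $B$ so small that they act linearly, preserve the trivialization, and send the finitely many relators to sections of $S^1\times B$. Multiplying along words gives bisections $b_h$ over $B$, for all $h\in\Gamma$, with
\[ b_g(hv)\,b_h(v)=b_{gh}(v)\,e^{ic(g,h;v)},\qquad c(g,h;0)=0 .\]
By associativity, $c$ is a $2$-cocycle with values in $C^\infty(B)$. By Remark \ref{rem-exact}, $c=-\delta u$, and we may assume that $u(h;0)=0$. Then $(h,z,v)\mapsto b_h(v)\,e^{iu(h;v)}z$ is an \'etale linearization.
\end{proof}

\begin{example}
The group $\Gamma=Sp_{2g}(\Zz)$, $g\geq3$, has property (T), but $H^2(\Gamma;\Rr)\neq0$. Take $K$ trivial in Theorem \ref{sharp}. We get a Lie groupoid with isotropy $\Gamma\times S^1$ and trivial isotropy representation which is not \'etale linearizable. So property (T) suffices for foliations, but not for groupoids.
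\end{example}

\subsection{\underline{The remaining problem}}
The module $C^\infty(K)$ is a completed sum of finite dimensional representations of $K$. The vanishing in (A) and (B) excludes resonances in each of them. The Hausdorffness prevents near-resonances from accumulating too fast. It thus plays the role of Siegel's condition on small divisors.

Theorem \ref{sharp} avoids this assumption for two reasons. The Hausdorffness in (A) follows from the vanishing in degree two, and the equation in degree two is linear. Neither reason is available in general. The simplest open case of the problem from the introduction is that of a finitely presented group of germs with orthogonal linear part and $H^1(\Gamma;C^\infty(K))=0$.

\begin{thebibliography}{99}

\bibitem{BS} U.~Bader and R.~Sauer, Higher Kazhdan property and unitary cohomology of arithmetic groups, preprint arXiv:2308.06517.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, New Mathematical Monographs 11, Cambridge University Press, 2008.

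\bibitem{Be} E.~J.~Benveniste, Rigidity of isometric lattice actions on compact Riemannian manifolds, \emph{Geom. Funct. Anal.} \textbf{10} (2000), 516--542.

\bibitem{CG} G.~Cairns and \'E.~Ghys, The local linearization problem for smooth $SL(n)$-actions, \emph{Enseign. Math.} \textbf{43} (1997), 133--171.

\bibitem{CC} A.~Candel and L.~Conlon, \emph{Foliations I}, Graduate Studies in Mathematics 23, American Mathematical Society, 2000.

\bibitem{CH} Y.~Cornulier and P.~de la Harpe, \emph{Metric geometry of locally compact groups}, EMS Tracts in Mathematics 25, 2016.

\bibitem{CMS} M.~Crainic, J.~N.~Mestre and I.~Struchiner, Deformations of Lie groupoids, \emph{Int. Math. Res. Not.} (2020), 7662--7746.

\bibitem{CS} M.~Crainic and I.~Struchiner, On the linearization theorem for proper Lie groupoids, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{46} (2013), 723--746.

\bibitem{Fi} D.~Fisher, First cohomology and local rigidity of group actions, preprint arXiv:math/0505520.

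\bibitem{FM} D.~Fisher and G.~Margulis, Almost isometric actions, property (T), and local rigidity, \emph{Invent. Math.} \textbf{162} (2005), 19--80.

\bibitem{TZ} \emph{Groups with Property (T) and the Zimmer program}, preprint arXiv:2612.17293.

\bibitem{Ha} R.~S.~Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} \textbf{7} (1982), 65--222.

\bibitem{dHF} M.~del Hoyo and R.~L.~Fernandes, Riemannian metrics on Lie groupoids, \emph{J. Reine Angew. Math.} \textbf{735} (2018), 143--173.

\bibitem{Se} R.~T.~Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} \textbf{15} (1964), 625--626.

\bibitem{Th} W.~P.~Thurston, A generalization of the Reeb stability theorem, \emph{Topology} \textbf{13} (1974), 347--352.

\bibitem{We} A.~Weinstein, Linearization of regular proper groupoids, \emph{J. Inst. Math. Jussieu} \textbf{1} (2002), 493--511.

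\bibitem{Ze} E.~Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, \emph{Comm. Pure Appl. Math.} \textbf{28} (1975), 91--140.

\bibitem{Zu} N.~T.~Zung, Proper groupoids and momentum maps: linearization, affinity, and convexity, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{39} (2006), 841--869.

\end{thebibliography}

\end{document}
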